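# Hypergraph maximal independent set is in RNC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a zero-error randomized parallel algorithm that finds a maximal independent set in any hypergraph with $n$ vertices and $m$ edges in $O(\log^4(n+m))$ time, using polynomially many processors. Whether polylogarithmic time is possible had been open since 1990. The algorithm computes the greedy independent set for a random vertex order. The analysis rests on a way of resampling the arrival times of vertices, which shows that random greedy makes all codegrees of any hypergraph small.

## 1. Introduction

Let $H=(V,E)$ be a hypergraph with $n$ vertices and $m$ nonempty edges, and put $N=n+m\ge2$. It has *rank at most $r$* if every edge has at most $r$ vertices, where $r\ge1$ is an integer. A vertex set is *dependent* if it contains an edge, and *independent* otherwise. The problem is to find an inclusion-wise maximal independent set (MIS).

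For graphs the problem is in NC [KW85, Lub86, ABI86]. Karp and Ramachandran [KR90] asked about hypergraphs, and Beame and Luby [BL90] proposed an algorithm that they conjectured to be in RNC. Bercea, Goyal, Harris and Srinivasan [BGHS14] call membership in (R)NC "one of the fundamental problems in the theory of parallel computing"; see also [Har18, KZ18].

### Previous results

To our knowledge, the best known time bounds with polynomially many processors are the following.

| Hypergraphs | Time | Source |
|---|---|---|
| arbitrary | $O(\sqrt n\log N)$ | Karp, Upfal, Wigderson [KUW88] |
| arbitrary | $\exp(O(\log N/\log\log N))$ | Harris [Har18], improving [BGHS14] |
| rank $r$ | $(\log n)^{O(2^r)}$ | Harris [Har18], improving [BL90, Kel92] |
| rank 3 | $O(\log^4 n)$ | Dahlhaus, Karpinski, Kelsen [DKK92] |
| linear | $\operatorname{polylog} n$ | Łuczak, Szymańska [ŁS97] |

The bounds of [Har18] and [DKK92] also hold deterministically.

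On graphs, the greedy algorithm with a random order has parallel depth $O(\log^2 n)$ [BFS12], and in fact $O(\log n)$ [FN19]; see [MS26] for its query depth. On hypergraphs, the random greedy process has been analysed under regularity and codegree assumptions [BB13].

### New results

Write $A+v$ for $A\cup\{v\}$ and $A-v$ for $A\setminus\{v\}$. Given a linear order $\prec$ on $V$, the *greedy algorithm* scans the vertices in order. It *accepts* a vertex if the accepted set stays independent, and *rejects* it otherwise. Its output $I$ is an MIS. We compute $I$ as follows.

> **Algorithm.** Choose $\prec$ uniformly at random. For $A\subseteq V$ let
> $$F(A)=\{v\in V:\ A\cup(S-v)\text{ is dependent for every edge } S \text{ whose last vertex is } v\}.$$
> Put $A_0=\emptyset$. In round $i+1$ compute $A_{i+1}=F(A_i)$. Stop when $A_{i+1}=A_i$, and output this set.

**Theorem A.** The algorithm always outputs $I$, within $n+1$ rounds. For every constant $c\ge1$ and every hypergraph of rank at most $r$, with probability at least $1-N^{-c}$ it stops within
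$$O\big(\min\{r,\log N\}\cdot\log^2N\big)$$
rounds. The implied constant depends only on $c$.

**Theorem B.** An MIS of an arbitrary hypergraph can be found on an EREW PRAM with $O(n(m+1)^2)$ processors in time
$$O\big(\min\{r,\log N\}\cdot\log^3N\big)\le O(\log^4N),$$
both in expectation and with probability $1-N^{-c}$. The output is always correct. For every fixed rank, $O(\log^3 N)$ time and $O(N)$ processors suffice.

So hypergraph MIS is in RNC. For fixed rank $r$, the exponent of the logarithm drops from order $2^r$ to $3$. Minimal hitting sets are the complements of maximal independent sets, and minimal set covers are the minimal hitting sets of the dual hypergraph. Both can therefore be found in RNC too.

We do not obtain a deterministic NC algorithm. Nor do we analyse the particular algorithm of Beame and Luby, which draws a new order in every round.

### Method and credits

The key lemma resembles the *obliviousness* of resampling, introduced by Harris [Har19] for the Lopsided Lovász Local Lemma. A resampling is oblivious if its effect on an event does not depend on the precise state inside that event. Resamplings of single atomic events can then be composed to handle conjunctions.

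Here the state is the vector of arrival times of the vertices, and we prove a one-sided analogue of obliviousness (Lemma 3). Suppose the greedy set at time $t$ is $J$ and that $J\cup Y$ is independent. Move the vertices of $Y$ to earlier times, all at most $t$. Then the greedy set at time $t$ becomes exactly $J\cup Y$, whatever the state was.

The outline of the proof, which bounds degrees and then counts increasing paths, follows [BFS12] and its directed version in [Har19]. The codegrees we track are those of [BL90, Kel92].

The known obstacle is that codegrees can increase as edges shrink. In [Har18], a large codegree is shown to have been large for a long time, which is unlikely. This is done by bounding its rate of growth, and the exponent doubles with each edge size. We get the corresponding step directly from Lemma 3 (see Lemma 5), with no induction on edge sizes.

Comparing greedy runs in which one vertex has been moved also underlies [YYI09] for graphs. Our proofs are self-contained apart from standard facts on finite Markov chains and parallel sorting.

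## 2. Correctness and chains

In this section the order is fixed. Let $I_{\prec u}$ be the set of accepted vertices preceding $u$.

**Lemma 1.** We have $A_0\subseteq A_1\subseteq\dots\subseteq I$. If $A_i\ne I$ then $A_{i+1}\ne A_i$.

*Proof.* The map $F$ is monotone and $A_0=\emptyset$, so the sequence is increasing.

Let $A\subseteq I$. If $v$ is rejected, then some edge $S$ has last vertex $v$ and $S-v\subseteq I$. The set $A\cup(S-v)$ is independent, so $v\notin F(A)$. Hence $F(A)\subseteq I$.

If $A\ne I$, let $v$ be the first vertex of $I\setminus A$. Any edge $S$ with last vertex $v$ contains a rejected vertex $w\prec v$. Then $I_{\prec w}+w$ is a dependent subset of $A\cup(S-v)$. Hence $v\in F(A)$. ∎

For an independent set $J$, a *$J$-circuit* is a minimal set $C\subseteq V\setminus J$ such that $J\cup C$ is dependent. Every $J$-circuit is nonempty and equals $S\setminus J$ for some edge $S$. No $J$-circuit contains another.

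Write $u\to v$ if $u$ is accepted and there are $I_{\prec u}$-circuits $C,C'$ with
$$u\in C,\qquad v\in C'\setminus C,\qquad C\cap C'\neq\emptyset,\qquad u\preceq w\preceq v\ \text{ for all } w\in C\cup C'. \tag{1}$$
In particular $u\prec v$. A *chain* is a sequence $u_0\to u_1\to\dots\to u_k$.

**Lemma 2.** If $v\in I\setminus A_{i+1}$, then $u\to v$ for some $u\in I\setminus A_i$. Consequently, if every chain has at most $\ell$ vertices, then $A_\ell=I$.

*Proof.* Let $B=\{a\in A_i:a\prec v\}$. For an edge $S$ with last vertex $v$, put $T(S)=B\cup(S-v)$, and call $S$ a *threat* if $T(S)$ is independent. Since $v\notin F(A_i)$, a threat exists.

A threat $S$ contains a rejected vertex. For each rejected $w\in S$, the set $T(S)\cup I_{\prec w}$ is dependent. Add the vertices of $I$ to $T(S)$ one at a time, in order, and let $u(S)$ be the vertex whose addition first makes the set dependent. Then $u(S)\notin B$, and
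$$u(S)\text{ precedes every rejected vertex of }S. \tag{2}$$
In particular $u(S)\prec v$, so $u(S)\in I\setminus A_i$.

Choose a threat $S_0$ for which $u=u(S_0)$ is as late as possible, and put $J=I_{\prec u}$. The set $T_0=J\cup T(S_0)$ is independent, and all its vertices precede $v$.

The set $S_0\setminus J$ contains a $J$-circuit $C'$. Write $C'=S\setminus J$ with $S$ an edge. Since $S\subseteq T_0+v$, the edge $S$ contains $v$ as its last vertex. The set $T=J\cup T(S)$ lies in $T_0$, so it is independent. Thus $S$ is a threat with $u(S)\succeq u$, and the choice of $S_0$ gives $u(S)=u$.

It follows that $T+u$ is dependent, so $(T+u)\setminus J$ contains a $J$-circuit $C$. We check (1).

- We have $u\in C$, because $T$ is independent.
- All vertices of $T+u$ precede $v$. So $v\in C'\setminus C$, and $v$ is last in $C\cup C'$.
- Since $J\cup C$ is dependent, $C$ contains a rejected vertex. All rejected vertices of $T+u$ lie in $S\setminus J=C'$. So $C\cap C'\ne\emptyset$.
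- Each $w\in C\cup C'$ is either an accepted vertex outside $J$ or a rejected vertex of $S$. So $u\preceq w$, by the definition of $J$ or by (2).

This proves the first statement. Iterating it, a vertex of $I\setminus A_\ell$ is the end of a chain with $\ell+1$ vertices. ∎

## 3. Oblivious resampling of arrival times

Give the vertices independent exponential *arrival times* $x_v$ of mean 1, and order them by arrival. This order is uniform. Ties have probability zero and are ignored. Let $I_t=I_t(x)$ be the set of vertices accepted by time $t$.

Call $v$ *free* for $J$ if $v\notin J$ and $J+v$ is independent. A vertex that is free for $I_t$ has not arrived by time $t$. By memorylessness, $(I_t)$ is therefore a continuous-time Markov chain on independent sets. It jumps from $J$ to $J+v$ at rate 1 for each free $v$.

Write $\mathbb P_J$ and $\mathbb E_J$ for this process started at $J$. It has the law of $J$ together with the greedy process of the hypergraph $H/J$, which has vertex set $V\setminus J$ and edges $S\setminus J$ for $S\in E$.

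**Lemma 3 (obliviousness).** Suppose $I_t(x)\cup Y$ is independent. Let $x'$ agree with $x$ outside $Y$ and satisfy $x'_y\le\min\{x_y,t\}$ for all $y\in Y$. Then $I_t(x')=I_t(x)\cup Y$.

*Proof.* Put $K=I_t(x)\cup Y$. Under $x'$, all of $K$ arrives by time $t$. We scan the vertices $v$ with $x'_v\le t$ in the order given by $x'$, and show by induction that $v$ is accepted exactly when $v\in K$.

If $v\in K$, then $v$ is accepted, because $K$ is independent and contains all previously accepted vertices.

If $v\notin K$, then $x_v=x'_v\le t$ and $v$ was rejected under $x$. So there is an edge $S\ni v$ such that every $w\in S-v$ lies in $I_t(x)$ and has $x_w<x_v$. Each such $w$ lies in $K$ and has $x'_w\le x_w<x'_v$, so it has already been accepted. Hence $v$ is rejected. ∎

**Lemma 4.** Let $t>0$.

(a) If $\mathbb P(I_t=J)>0$, $v\in J$ and $0\le h\le t$, then
$$\mathbb P(x_v>t-h\mid I_t=J)\le h/t.$$

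(b) If $K$ is independent, $J\subseteq K$ and $Y\subseteq K\setminus J$, then
$$\mathbb P_J(I_t=K)\ge(1-e^{-t})^{|Y|}\;\mathbb P_J(I_t\cup Y=K).$$

*Proof.* (a) Fix all arrival times except $x_v$. The values of $x_v$ for which $I_t=J$ lie in $(0,t]$. By Lemma 3 with $Y=\{v\}$, they form an initial interval, up to ties. So the conditional density of $x_v$ is nonincreasing on $(0,t]$, and it gives mass at most $h/t$ to $(t-h,t]$. Now average over the other times.

(b) By passing to $H/J$ we may assume $J=\emptyset$. Form $x'$ by replacing $x_y$ with $x_y\bmod t$ for each $y\in Y$. An exponential variable reduced modulo $t$ has density $e^{-s}/(1-e^{-t})$ on $(0,t)$. Thus $x'$ has the law of $x$ conditioned on all of $Y$ arriving by time $t$, an event of probability $(1-e^{-t})^{|Y|}$. By Lemma 3, $I_t(x)\cup Y=K$ implies $I_t(x')=K$. ∎

## 4. Random greedy makes every hypergraph sparse

In this section $H$ has rank at most $r$. For an independent set $J$, let $d_j(J,X)$ be the number of $J$-circuits $C\supseteq X$ with $|C\setminus X|=j$. Call $J$ *$\kappa$-sparse* if
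$$d_j(J,X)\le \kappa^j/j!\qquad\text{for all nonempty }X\subseteq V\text{ and all }j\ge1 .$$

We first show that circuits are destroyed slowly. We then show that few slowly destroyed circuits can share a nonempty set $X$.

Say that an independent set $J$ *spares* a nonempty set $C$ if $J\cup(C-y)$ is independent for every $y\in C$. If $J$ spares $C$, then so does every subset of $J$. Also, $J$ spares every $J$-circuit.

If $J$ spares $C$, let $b(J,C)$ be the number of vertices $u$, free for $J$, such that $J+u$ does not spare $C$. Otherwise put $b(J,C)=0$. Thus $b(J,C)$ is the rate at which the process in state $J$ ceases to spare $C$.

**Lemma 5.** For every nonempty $C$ and all $t,D>0$,
$$\mathbb P\big(b(I_t,C)\ge D\big)\le2e^{-Dt/(8r)}.$$

*Proof.* Put $h=t/(4r)$. Let $\mathcal G$ be the event that $b(I_s,C)\ge D/2$ for all $s\in[t-h,t]$.

From each state of the family $\{J:b(J,C)\ge D/2\}$, the process leaves the family at rate at least $D/2$. Indeed, each jump counted by $b$ leads to a state with $b=0$. Hence
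$$\mathbb P(\mathcal G)\le e^{-Dh/2}=e^{-Dt/(8r)}.$$
It now suffices to show that $\mathbb P(\mathcal G\mid I_t=J)\ge1/2$ whenever $b(J,C)\ge D$ and $\mathbb P(I_t=J)>0$.

Fix such a $J$ and condition on $I_t=J$. Let $U$ be the set of vertices counted by $b(J,C)$. For each $u\in U$ choose, depending only on $J$, a vertex $y_u\in C$ and an edge
$$S_u\subseteq(J+u)\cup(C-y_u).$$
Call $u$ *old* if all of $S_u\cap J$ arrives by time $t-h$. By Lemma 4(a), $u$ fails to be old with probability at most $rh/t=1/4$. By Markov's inequality, with probability at least $1/2$ at least half of $U$ is old.

Let $s\in[t-h,t]$. Since $I_s\subseteq J$, the set $I_s$ spares $C$, and every $u\in U$ is free for $I_s$. If $u$ is old, then $S_u\subseteq(I_s+u)\cup(C-y_u)$, so $u$ is counted by $b(I_s,C)$. Thus $\mathcal G$ holds whenever at least half of $U$ is old. ∎

Put $\sigma_s(J,C)=\mathbb P_J(I_s\text{ spares }C)$.

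**Lemma 6.** For every independent $J$, every nonempty $X$ and every $s>0$,
$$\sum_{\substack{C\text{ a }J\text{-circuit}\\ C\supsetneq X}}(1-e^{-s})^{|C\setminus X|}\;\sigma_s(J,C)\le1 .$$

*Proof.* For each $C$ in the sum, put $Y=C\setminus X$. Let $\mathcal K_C$ be the family of independent sets $K\supseteq J\cup Y$ such that $(K\cup X)-y$ is independent for every $y\in Y$.

These families are pairwise disjoint. To see this, let $C\ne C'$ and pick $y\in C\setminus C'$. Then $y\in C\setminus X$ and $y\notin J$. If $K\in\mathcal K_{C'}$, then $(K\cup X)-y$ contains the dependent set $J\cup C'$. So $K\notin\mathcal K_C$.

Now start the process at $J$, and suppose $I_s$ spares $C$. The set $I_s\cup Y$ is independent, because $Y$ is a proper subset of $C$. For $y\in Y$, the set $(I_s\cup Y\cup X)-y$ lies in $I_s\cup(C-y)$, so it is independent too. Hence $I_s\cup Y\in\mathcal K_C$. Summing Lemma 4(b) over $K\in\mathcal K_C$ gives
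$$\mathbb P_J(I_s\in\mathcal K_C)\ge(1-e^{-s})^{|Y|}\,\sigma_s(J,C).$$
By disjointness, the left sides sum to at most 1. ∎

**Theorem 7 (residual sparsity).** For $t>0$ and $D\ge r$,
$$\mathbb P(I_t\text{ is not }11D\text{-sparse})\le4nm\,e^{2r-Dt/(8r)}.$$

*Proof.* Define
$$\eta(J,C)=n\int_0^1\mathbb P_J\big(b(I_s,C)\ge D\big)\,ds .$$
By the Markov property and Lemma 5,
$$\mathbb E\,\eta(I_t,C)=n\int_t^{t+1}\mathbb P\big(b(I_s,C)\ge D\big)\,ds\le2n\,e^{-Dt/(8r)}.$$
There are at most $m2^r$ nonempty subsets of edges. By Markov's inequality and a union bound, except with probability $4nm(2e)^re^{-Dt/(8r)}$, the set $J=I_t$ satisfies
$$\eta(J,C)\le e^{-r}/2\qquad\text{for every nonempty subset } C \text{ of an edge.} \tag{3}$$
Since $2e<e^2$, it remains to show that (3) makes $J$ $11D$-sparse.

Let $C$ be a $J$-circuit, and write $\sigma_s=\sigma_s(J,C)$. Then $\sigma_0=1$. Once the process stops sparing $C$, it never spares $C$ again. Also $b\le n$, and $b$ vanishes on states that do not spare $C$. Therefore
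$$\frac{d\sigma_s}{ds}=-\mathbb E_J\,b(I_s,C)\ \ge\ -D\sigma_s-n\,\mathbb P_J\big(b(I_s,C)\ge D\big).$$
Multiplying by $e^{Ds}$ and integrating gives
$$\sigma_s\ge e^{-Ds}-\eta(J,C)\qquad(0\le s\le1).$$

Let $1\le j\le r$ and take $s=j/D\le1$. By (3), $\sigma_s(J,C)\ge e^{-j}/2$ for every $J$-circuit $C$. Also $1-e^{-s}\ge s/2$. So for every nonempty $X$, Lemma 6 yields
$$d_j(J,X)\le2e^j\Big(\frac{2D}{j}\Big)^j\le\frac{(4eD)^j}{j^j}\le\frac{(11D)^j}{j!}.$$
For $j>r$ we have $d_j(J,X)=0$. ∎

## 5. Chains are short

**Proposition 8.** Let $H$ have rank at most $r$, at most $N$ vertices and at most $N$ edges. Let $0<a\le1$, and let $L$ be a positive integer. With probability at least $1-5N^3e^{2r-L}$, every chain whose vertices all arrive in $(a,2a]$ has at most $1409\,rL$ vertices.

*Proof.* Put
$$D=8rL/a,\qquad\kappa=11D,\qquad\lambda=16\kappa,\qquad\ell=1409\,rL .$$
Then $D\ge r$ and $\lambda a=1408\,rL$.

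*Step 1: sparsity at acceptance times.* The process jumps at total rate at most $N$. By Theorem 7, the expected number of jumps during $(a,2a]$ from states that are not $\kappa$-sparse is at most
$$N\int_a^{2a}\mathbb P(I_t\text{ is not }\kappa\text{-sparse})\,dt\le4N^3e^{2r-L}.$$
So, except with this probability, $I_{\prec u}$ is $\kappa$-sparse for every accepted $u$ arriving in $(a,2a]$.

*Step 2: one step of a chain.* We do not condition on the event of Step 1. Instead, define
$$w(u,v)=\begin{cases}e^{-\lambda(x_v-x_u)}&\text{if }u\to v\text{ and }I_{\prec u}\text{ is }\kappa\text{-sparse},\\ 0&\text{otherwise.}\end{cases}$$
Let $\mathcal F_u$ be the history up to and including the arrival of $u$, that is, which vertices have arrived and when. By (1), $w(u,v)$ is determined by $\mathcal F_v$. We claim that
$$\mathbb E\Big[\sum_v w(u,v)\ \Big|\ \mathcal F_u\Big]\le e^{-1}. \tag{4}$$

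The history $\mathcal F_u$ determines $J=I_{\prec u}$ and whether $u$ is accepted. We may assume that $u$ is accepted and $J$ is $\kappa$-sparse. Given $\mathcal F_u$, the delays $x_z-x_u$ of the vertices $z$ that have not yet arrived are independent exponentials of mean 1. If $\tau$ is the maximum of $k$ such delays, then
$$\mathbb E\,e^{-\lambda\tau}=\int_0^\infty\lambda e^{-\lambda s}(1-e^{-s})^k\,ds\le\frac{k!}{\lambda^k}. \tag{5}$$

Consider a pair of $J$-circuits $C,C'$ with $u\in C$, $C\cap C'\ne\emptyset$ and $C'\not\subseteq C$. Put $i=|C|-1$ and $j=|C'\setminus C|$. Then $j\ge1$, and $i\ge1$ because $u$ is accepted.

This pair can satisfy (1) only if no vertex of $C\cup C'$ arrived before $u$, and only for the last vertex $v$ of $C\cup C'$. In that case $x_v-x_u$ is the maximum of $i+j$ delays. By (5), the pair contributes at most $(i+j)!/\lambda^{i+j}$ to the left side of (4).

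For given $i$ and $j$, sparsity leaves at most $\kappa^i/i!$ choices for $C$. There are then at most $2^{i+1}$ choices for the nonempty set $X=C\cap C'$, and at most $\kappa^j/j!$ choices for $C'$. Since $(i+j)!\le2^{i+j}\,i!\,j!$, the left side of (4) is at most
$$2\sum_{i\ge1}\Big(\frac{4\kappa}{\lambda}\Big)^i\sum_{j\ge1}\Big(\frac{2\kappa}{\lambda}\Big)^j=2\cdot\frac13\cdot\frac17<e^{-1}.$$

*Step 3: long chains.* Let $Z_0(v)=1$ and $Z_{k+1}(v)=\sum_u Z_k(u)\,w(u,v)$. By induction, $Z_k(u)$ is determined by $\mathcal F_u$. So (4) gives
$$\mathbb E\sum_v Z_{k+1}(v)\le e^{-1}\,\mathbb E\sum_u Z_k(u),$$
and hence $\mathbb E\sum_vZ_\ell(v)\le Ne^{-\ell}$.

Suppose the event of Step 1 holds and some chain $u_0\to\dots\to u_\ell$ arrives within $(a,2a]$. Its weights multiply to $e^{-\lambda(x_{u_\ell}-x_{u_0})}\ge e^{-\lambda a}$. Thus $\sum_vZ_\ell(v)\ge e^{-\lambda a}$. By Markov's inequality, this has probability at most $Ne^{\lambda a-\ell}=Ne^{-rL}$. Adding the failure probability of Step 1 proves the proposition. ∎

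## 6. Proofs of the main theorems

### Proof of Theorem A

Correctness and the bound of $n+1$ rounds follow from Lemma 1. By Lemma 2, it remains to bound the length of chains. Put
$$M=\lceil(2c+14)\log_2N\rceil,\qquad\rho=\min\{r,5M\},\qquad L=11M .$$

*Covering the arrival times.* Except with probability $n(2^{-M}+e^{-M})\le2N2^{-M}$, all vertices arrive in $(2^{-M},M]$. This range is covered by fewer than $2M$ intervals $(k+a,k+2a]$, namely those with
$$k=0,\ a=2^{-i}\quad(1\le i\le M)\qquad\text{or}\qquad a=1,\ k\in\{0,\dots,M-2\}.$$

*Reducing the rank.* Fix $k\in\{0,\dots,M-2\}$ and condition on the history up to time $k$. Let $V_k$ be the set of vertices that have not arrived. Their shifted times $x_v-k$ are independent exponentials of mean 1. Let $H_k$ be the hypergraph on $V_k$ whose edges are the sets $S\setminus I_k$, for $S\in E$, that lie in $V_k$ and have at most $\rho$ vertices.

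Let $W_k$ be the set of vertices arriving in $(k,k+2]$. Let $\mathcal B_k$ be the event that some set $S\setminus I_k$ with more than $\rho$ vertices lies in $W_k$. This is impossible if $\rho=r$. Otherwise $\rho=5M$, and since $(1-e^{-2})^5<1/2$,
$$\mathbb P(\mathcal B_k)\le m(1-e^{-2})^{5M}\le N2^{-M}.$$

Suppose $\mathcal B_k$ does not occur. Then for every $T\subseteq W_k$, the set $I_k\cup T$ is independent in $H$ exactly when $T$ is independent in $H_k$. So the greedy processes of $H$ and $H_k$ accept the same vertices of $W_k$. At each arrival in $W_k$, they also have the same circuits inside $W_k$. By (1), a relation $u\to v$ with $u,v\in W_k$ involves only such circuits. Hence every chain of $H$ inside $W_k$ is a chain of $H_k$.

*Summing up.* For each interval $(k+a,k+2a]$, apply Proposition 8 to $H_k$ with the shifted times, conditionally on the history up to time $k$. Each application fails with probability at most $5N^3e^{2\rho-L}\le5N^32^{-M}$. The total probability of all the exceptional events is at most
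$$(2N+MN+10MN^3)\,2^{-M}\le13MN^3\,2^{-M}\le N^7\,2^{-M/2}\le N^{-c}.$$
Here we used $13\le N^4$ and $M\le2^{M/2}$.

Arrival times increase along a chain, so the part of a chain in one interval is again a chain. Outside the exceptional events, every chain of $H$ therefore has at most
$$2M\cdot1409\,\rho L=O\big(\min\{r,\log N\}\cdot\log^2N\big)$$
vertices. ∎

### Proof of Theorem B

Give each vertex a random label of $\lceil(c+3)\log_2N\rceil$ bits, and order the vertices by label, breaking ties by index. The labels are distinct except with probability $N^{-c-1}$. Given that they are distinct, the order is uniform. Apply Theorem A with $c+1$ in place of $c$. Its bound on the number of rounds then holds with probability at least $1-N^{-c}$. The bound also holds in expectation, since there are never more than $n+1$ rounds. The output is an MIS for every order.

Compute the last vertex $v_S$ of each edge $S$ once. To evaluate $F(A)$, test for each pair of edges $S,S'$ whether $S'\subseteq A\cup(S-v_S)$. Take the OR over $S'$, and then, for each vertex $v$, the AND over the edges $S$ with $v_S=v$. With the incidence matrix, and binary trees for copying and combining values, a round takes $O(\log N)$ time on $O(n(m+1)^2)$ EREW processors.

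For fixed $r$, represent the edges as lists. The set $A\cup(S-v_S)$ is dependent exactly when some subset of $S-v_S$ equals $S'\setminus A$ for an edge $S'$. Altogether there are $O(m)$ sets of these two kinds, each of constant size. All the tests can be done by sorting these sets and scanning the sorted list. Concurrent memory accesses are also resolved by sorting. With parallel merge sort [Col88], a round takes $O(\log N)$ time on $O(N)$ EREW processors. ∎
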